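\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Bx}{\mathrm{Box}}

\begin{document}

\title{Quasi-isometric rigidity of wreath products\\ over arbitrary base groups}
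\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every quasi-isometry $N\wr G\to M\wr H$ between wreath products of finitely generated groups, with non-trivial lamps and infinite bases, induces a quasi-isometry $G\to H$. If $G$ is one-ended, it is moreover at bounded distance from an aptolic quasi-isometry. When $N$ and $M$ have polynomial growth of degrees $n,m\ge1$, we deduce that every such quasi-isometry is quasi-$\frac mn$-to-one, except when $G$ is two-ended, where this is false. This removes the aptolicity hypothesis from a theorem of Dumoncel. As applications, we classify up to quasi-isometry the wreath products with finite or virtually abelian lamps over all infinite finitely generated bases, and we answer questions of Dumoncel and of Genevois and Tessera.
\end{abstract}

{\small\noindent\textbf{MSC-classification:} Primary 20F65; Secondary 20F69, 20E22.}

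\tableofcontents

\section{Introduction}

A wreath product $N\wr G$ comes with a projection $\pi$ onto its base $G$, which records the position of the lamplighter. By a theorem of Neumann~\cite{Neu64}, the kernel of $\pi$ is a characteristic subgroup when $G$ is infinite. This article asks whether $\pi$ can also be recovered from the large-scale geometry of $N\wr G$. Throughout, lamp groups and base groups are finitely generated.

A positive answer is known in three situations. Eskin, Fisher and Whyte treated finite lamps over two-ended bases~\cite{EFW12,EFW13}. Genevois and Tessera treated finite lamps over finitely presented one-ended bases~\cite{GT24b}, and then over bases with the thick bigon property~\cite{GT24a}. Finally, Bensaid, Genevois and Tessera~\cite{BGT24} allowed infinite lamps, when the bases are finitely presented and can be neither embedded in, nor coarsely separated by subspaces of, powers of the lamp groups. This covers lamps of subexponential growth over finitely presented bases in their class $\mathcal M_{\exp}$, but not a group as simple as $\Z\wr\Z^2$. We refer to~\cite{Dum26} for a recent account. In the last two situations, quasi-isometries have the following form, up to bounded distance.

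\begin{definition}
A quasi-isometry $N\wr G\to M\wr H$ is \emph{aptolic} if it can be written as $(c,p)\mapsto(\alpha(c),\beta(p))$, with $\alpha\colon N^{(G)}\to M^{(H)}$ and $\beta\colon G\to H$, and has a quasi-inverse of the same form.
\end{definition}

A quasi-isometry is \emph{quasi-$k$-to-one} if the preimage of each finite set $B$ has $k|B|$ elements, up to an error $O(|\partial B|)$. The factors $k$ realised by the self-quasi-isometries of an amenable group $\Gamma$ form its \emph{scaling group} $\Sc(\Gamma)$~\cite{GT22}. Dumoncel's theorem~\cite[Theorem~A]{Dum25} concerns lamps $N,M$ of polynomial growth of degrees $n,m$ over amenable bases $G,H$. It states that if all quasi-isometries $N\wr G\to M\wr H$ are aptolic up to bounded distance, then they are all quasi-$\frac mn$-to-one. Through~\cite{BGT24}, it applies to finitely presented bases in $\mathcal M_{\exp}$.

Our first result shows that no assumption is needed to recover $\pi$.

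\begin{theoremletter}\label{thm:A}
Let $N,M$ be non-trivial groups and let $G,H$ be infinite groups. For every quasi-isometry $\varphi\colon N\wr G\to M\wr H$, there is a quasi-isometry $\beta\colon G\to H$ such that $\pi\circ\varphi$ is at bounded distance from $\beta\circ\pi$. If $G$ is one-ended, then $\varphi$ is at bounded distance from an aptolic quasi-isometry.
\end{theoremletter}

We say that $\beta$ is \emph{induced} by $\varphi$. The last assertion fails for every base with more than one end (Remark~\ref{rem:ends}). With Theorem~\ref{thm:A} we can determine exactly over which infinite bases the conclusion of Dumoncel's theorem holds.

\begin{theoremletter}\label{thm:B}
Let $N$ have polynomial growth of degree $n\ge1$, let $M$ be non-trivial, and let $G,H$ be infinite. Let $\varphi\colon N\wr G\to M\wr H$ be a quasi-isometry. Then $M$ has polynomial growth of some degree $m\ge1$, and:
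\begin{enumerate}[label=(\roman*)]
\item the induced quasi-isometry $G\to H$ is quasi-$\frac mn$-to-one;
\item if $G$ is not two-ended, then $\varphi$ is quasi-$\frac mn$-to-one;
\item if $G$ is two-ended, then $\Sc(N\wr G)\supset\Q_{>0}$, so that some quasi-isometry $N\wr G\to M\wr H$ is not quasi-$\frac mn$-to-one.
\end{enumerate}
\end{theoremletter}

Thus, for such an $N$ and an infinite amenable $G$, the group $\Sc(N\wr G)$ is trivial if and only if $G$ is one-ended. Items (i) and (ii) extend, with another factor, to all infinite lamp groups of finite asymptotic dimension (Proposition~\ref{prop:general}).

\medskip
\noindent\textbf{Virtually abelian lamps.} The next classification was obtained in~\cite{Dum25} for finitely presented amenable bases in $\mathcal M_{\exp}$, and its first item also for virtually abelian bases.

\begin{theoremletter}\label{thm:C}
Let $A_1,A_2$ be virtually abelian of growth degrees $d_1,d_2\ge1$, and let $G,H$ be infinite.
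\begin{enumerate}[label=(\roman*)]
\item $A_1\wr G$ and $A_2\wr H$ are quasi-isometric if and only if there is a quasi-$\frac{d_2}{d_1}$-to-one quasi-isometry $G\to H$.
\item If $G$ is amenable and one-ended, they are biLipschitz equivalent if and only if $d_1=d_2$ and $G,H$ are biLipschitz equivalent. For all other $G$, they are biLipschitz equivalent as soon as they are quasi-isometric.
\end{enumerate}
\end{theoremletter}

For example, $\Z\wr\Z^k$ and $\Z^2\wr\Z^k$ are quasi-isometric for all $k\ge1$, but biLipschitz equivalent only for $k=1$. By iteration we settle~\cite[Question~6.6]{Dum25}. The criterion proposed there is correct for $k\ge2$ and has one condition too many for $k=1$.

\begin{corollaryletter}\label{cor:D}
Let $n_i,m_i,k,k'\ge1$. The groups
\[
\Z^{n_1}\wr(\Z^{n_2}\wr\cdots(\Z^{n_r}\wr\Z^k))\quad\text{and}\quad\Z^{m_1}\wr(\Z^{m_2}\wr\cdots(\Z^{m_r}\wr\Z^{k'}))
\]
are quasi-isometric if and only if $k=k'$ and the ratios $m_i/n_i$ coincide, where $1\le i\le r$ if $k\ge2$, and $1\le i\le r-1$ if $k=1$.
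\end{corollaryletter}

\noindent\textbf{Finite lamps and lamplighter-rigidity.} The classification found by Genevois and Tessera over finitely presented one-ended bases turns out to hold over all infinite bases.

\begin{theoremletter}\label{thm:E}
Let $E,F$ be non-trivial finite groups and let $G,H$ be infinite.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is non-amenable, $E\wr G$ and $F\wr H$ are quasi-isometric if and only if $|E|,|F|$ have the same prime divisors and $G,H$ are quasi-isometric.
\item If $G$ is amenable, they are quasi-isometric if and only if there are integers $a,r,s\ge1$ with $|E|=a^r$ and $|F|=a^s$, and a quasi-$\frac sr$-to-one quasi-isometry $G\to H$.
\end{enumerate}
\end{theoremletter}

This includes lamplighters over free groups, whose classification is asked for in~\cite[Section~7]{GT24b}. Following~\cite{Dum25}, call $H$ \emph{lamplighter-rigid} if the groups $\Z_n\wr H$, $n\ge2$, are pairwise not quasi-isometric. The case of finite $N$ below answers~\cite[Question~6.5]{Dum25}.

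\begin{corollaryletter}\label{cor:F}
An infinite group $H$ is lamplighter-rigid if and only if it is amenable and $\Sc(H)\cap\Q=\{1\}$. This holds for $H=N\wr G$ whenever $G$ is amenable and one-ended, and $N$ is a non-trivial group of polynomial growth, possibly finite.
\end{corollaryletter}

\noindent\textbf{About the proof.} The works~\cite{GT24b,GT24a,BGT24} recognise the cosets of the base through embedding theorems, and this is where their hypotheses come from. We measure instead how long a loop must become when it is pushed to distance $\tau$ by a coarse homotopy. The lamplighter can do this by carrying a load of lamps of size $\tau$ along the loop, at a cost of about $\tau$ times the distance travelled in the base. For suitable loops we prove a corresponding lower bound, and so distances in the base become visible. Finite lamps are handled at a large scale $R$, where a ball of the base holds many more than $R$ lamps unless the base is two-ended. For finite lamps over two-ended bases we do not give a new proof and quote~\cite{EFW12,EFW13}.

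Several ideas are borrowed. The principle that a coarse homotopy cannot exchange the order in which distant lamps are switched is due to Genevois and Tessera. Our way of pushing loops is in the spirit of the thick bigon property for infinite lamps~\cite[Proposition~1.3]{GT24a}. Passing from a sublinear to a bounded error is also a step of~\cite{EFW12}. Scaling factors are obtained by counting lamps, as in~\cite{GT24b,Dum25}, and Proposition~\ref{prop:primes} is inspired by Cooper's appendix to~\cite{FM98}.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:2} collects preliminaries, and Section~\ref{sec:3} proves the two estimates on loops. Theorem~\ref{thm:A} is proved in Section~\ref{sec:4} and the other statements in Section~\ref{sec:5}. Section~\ref{sec:6} discusses other lamp groups and what remains open.

\section{Coarse geometry and scaling quasi-isometries}\label{sec:2}

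\subsection{Notations}

Groups are identified with their Cayley graphs for finite symmetric generating sets not containing $1$. A finite group is generated by all its non-trivial elements, and $\Z_n=\Z/n\Z$. Balls $B(x,R)$ are closed, $A^{+R}$ is the closed $R$-neighbourhood of $A$, and $\partial A=A^{+1}\setminus A$. Paths are edge paths, $|\gamma|$ is the length of $\gamma$, and $d(\gamma,\gamma')$ is the least distance between a vertex of $\gamma$ and a vertex of $\gamma'$.

Let $C\ge1$ be an integer. Maps $\varphi\colon X\to Y$ and $\psi\colon Y\to X$ form a \emph{$C$-pair} if both are $C$-Lipschitz and both compositions are within $C$ of the identity. A map between connected graphs is a quasi-isometry if and only if it belongs to such a pair. In this case
\begin{equation}\label{eq:lower}
d(\varphi(x),\varphi(x'))\ge d(x,x')/C-2 .
\end{equation}

\subsection{Coarse homotopies}

Let $r\ge2$. Two loops are \emph{$r$-homotopic} if they are related by finitely many cyclic shifts and insertions or deletions of closed subpaths of length at most $r$. For a group $X$, let $X_r$ be the group with the same generators, subject to all relations of $X$ of length at most $r$. Suppose that $w,w',a$ are words, that $w$ is trivial in $X$, and that $w'=a^{-1}wa$ in $X_r$. Then the loop labelled $w$ at $x$ is $r$-homotopic to the loop labelled $w'$ at $xa$.

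Given a $C$-pair $(\varphi,\psi)$, we extend $\varphi$ to paths by sending each unoriented edge to a fixed geodesic. Then $|\varphi(\gamma)|\le C|\gamma|$, and $r$-homotopic loops have $Cr$-homotopic images.

\begin{lemma}\label{lem:pull}
For every loop $\lambda$ based at $\varphi(x)$, there is a loop $\lambda^*$ based at $x$ such that $|\lambda^*|\le2C|\lambda|$ and $\varphi(\lambda^*)$ is $5C^2$-homotopic to $\lambda$ without cyclic shifts.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_k$ be the vertices of $\lambda$. Put $x_0=x_k=x$, and $x_i=\psi(y_i)$ for the other $i$. Then $d(x_i,x_{i+1})\le2C$, and we obtain $\lambda^*$ by joining consecutive $x_i$ by geodesics. As $d(\varphi(x_i),y_i)\le C$, the loops $\varphi(\lambda^*)$ and $\lambda$ bound a ladder whose cells have length at most $2C^2+2C+1$.
\end{proof}

\subsection{Measure-scaling quasi-isometries}

A quasi-isometry $f\colon G\to H$ is \emph{quasi-$k$-to-one} if there is $K$ such that $\bigl|k|B|-|f^{-1}(B)|\bigr|\le K|\partial B|$ for all finite $B\subset H$. We use the following facts freely. They are proved in~\cite{GT22,Why99} and recalled in~\cite{Dum25}.
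\begin{itemize}
\item The property is stable under bounded perturbation. Factors multiply under composition, and are inverted by passing to a quasi-inverse.
\item Between amenable groups the factor is unique. Between non-amenable groups, every quasi-isometry is quasi-$k$-to-one for all $k>0$.
\item (Whyte's theorem) A quasi-isometry is quasi-one-to-one if and only if it is at bounded distance from a bijection, which is then biLipschitz.
\item The inclusion of a subgroup of finite index $j$ is quasi-$\frac1j$-to-one.
\item $\Sc(\Z^d)=\Sc(\mathrm{BS}(1,2))=\R_{>0}$ for $d\ge1$. Consequently, a virtually abelian group of growth degree $d\ge1$ is biLipschitz equivalent to $\Z^d$.
\end{itemize}

\begin{lemma}\label{lem:criterion}
Let $(\beta,\bar\beta)$ be a $C$-pair between $G$ and $H$, and let $k>0$. Suppose that
\[
|A|\le k\,|\beta(A)^{+C}|\qquad\text{and}\qquad k\,|B|\le|\bar\beta(B)^{+C}|
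\]
for all finite connected $A\subset G$ and $B\subset H$. Then $\beta$ is quasi-$k$-to-one.
\end{lemma}

\begin{proof}
Let $B$ be finite and connected, and put $K=C^2+2C$. The set $A=\bar\beta(B)^{+C}$ is connected, contains $\beta^{-1}(B)$, and satisfies $\beta(A)^{+C}\subset B^{+K}$. Hence
\[
k|B|\le|A|\le|\beta^{-1}(B^{+K})|\qquad\text{and}\qquad|\beta^{-1}(B)|\le|A|\le k|B^{+K}| .
\]
The fibres of $\beta$ have bounded size and $|B^{+K}\setminus B|=O(|\partial B|)$, so the required estimate holds for $B$. For a general finite $B$, sum over its components. Their boundaries lie in $\partial B$, and each vertex of $\partial B$ is adjacent to boundedly many of them.
\end{proof}

\section{Loops in wreath products}\label{sec:3}

From now on $X=N\wr G$ and $Y=M\wr H$, where $N,M$ are non-trivial and $G,H$ are infinite.

\subsection{Wreath products}

A vertex $x=(c,p)$ of $X$ consists of a finitely supported \emph{colouring} $c\in N^{(G)}$ and an \emph{arrow} $p=\pi(x)\in G$. An edge either moves the arrow to a neighbour, or multiplies $c(p)$ on the right by a generator of $N$. Writing $\|c\|=\sum_g|c(g)|_N$, we have $d((c,p),(c',p'))\ge\|c^{-1}c'\|$. We denote by $\mathcal L(A)$ the group of colourings supported in $A$.

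For $Z\subset G$, let $d_Z(x,x')$ be the distance between the vertices obtained from $x=(c,p)$ and $x'=(c',p')$ by erasing all colours outside $Z$. This is a pseudo-metric, and
\begin{equation}\label{eq:dZ}
d_Z(x,x')\le d(x,x'),\qquad
d_Z(x,x')=\begin{cases}d(x,x')&\text{if $c=c'$ outside $Z$,}\\ d(p,p')&\text{if $c=c'$ on $Z$.}\end{cases}
\end{equation}
For an integer $R\ge1$, the \emph{box} of radius $R$ around $x=(c,p)$ is the connected set
\[
\Bx(x,R)=\{(c',p') : p'\in B(p,R),\ c'=c\text{ outside }B(p,R)\}.
\]
Put $V_X(R)=|B_G(1,R)|$ if $N$ is finite, and $V_X(R)=\infty$ otherwise. Call $X$ \emph{exceptional} if $N$ is finite and $G$ is two-ended.

\begin{lemma}\label{lem:load}
Let $R\ge1$ be an integer.
\begin{enumerate}[label=(\roman*)]
\item For every integer $1\le\tau\le V_X(R)$ and every $x=(c,p)$, there is a path of length at most $3\tau$ in $\Bx(x,R)$ from $x$ to a vertex $(c\xi,p)$ with $\|\xi\|=\tau$. Its label can be chosen independently of $x$.
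\item If $N$ is finite, $x$ is joined to each vertex of $\Bx(x,R)$ by a path of length at most $4V_X(R)$ in this box. Moreover $V_X(3kR)\ge kV_X(R)$ for all integers $k\ge1$.
\item If $X$ is not exceptional, then $V_X(R)/R\to\infty$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $N$ is infinite, read a geodesic word of length $\tau$ in $N$. Otherwise, walk around a subtree of $B(p,R)$ that contains $p$ and has $\tau$ vertices, changing each colour once.

(ii) Walk around a spanning tree of $B(p,R)$, setting the colours, and then go to the final position. For the inequality, place $k$ disjoint balls of radius $R$ along a geodesic.

(iii) An infinite group that is not two-ended has at least quadratic growth~\cite{WD84}.
\end{proof}

\subsection{Pushing loops away}

\begin{lemma}\label{lem:commute}
Let $w,w'$ be two words read from the same vertex of $X$. Suppose that along both the arrow stays within $\rho$ of its initial position, that it ends at the same place, and that each lamp receives the same sequence of generators of $N$. Then $w=w'$ in $X_{8\rho+4}$.
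\end{lemma}

\begin{proof}
We may start at the identity. Fix a geodesic word $t_g$ for each $g\in B_G(1,\rho)$. The relations $t_gs=t_{gs}$, for generators $s$ of $G$, have length at most $2\rho+1$. They turn each of our words into a product of conjugates $t_gat_g^{-1}$ of generators $a$ of $N$, followed by $t_p$, where $p$ is the final arrow. Two such conjugates with different $g$ commute, by a relation of length at most $8\rho+4$.
\end{proof}

\begin{proposition}\label{prop:push}
Let $1\le R\le\tau\le V_X(R)$, with $R,\tau$ integers. Let $\gamma$ be a loop in $X$ made of $k\ge2$ consecutive paths, each contained in the box of radius $R$ around its initial vertex. Then $\gamma$ is $140R$-homotopic to a loop $\gamma'$ such that
\[
|\gamma'|\le|\gamma|+70k\tau\qquad\text{and}\qquad d(\gamma,\gamma')\ge\tau-|\gamma| .
\]
\end{proposition}

\begin{proof}
Indices are taken modulo $k$. Let the $i$-th path go from $x_i$ to $x_{i+1}$ with label $w_i$, and put $p_i=\pi(x_i)$. On a geodesic issuing from $p_i$, consider the points at distances $5R$, $10R$ and $15R$. A ball of radius $R$ meets at most one of the three balls of radius $R$ centred at these points. We can therefore choose successively one of these points $q_i$ for each $i$, so that the balls $D_i=B(q_i,R)$ satisfy $D_i\cap D_{i+1}=\emptyset$ for all $i$. Note also that $D_i\cap B(p_i,R)=\emptyset$.

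Let $u$ be the label given by Lemma~\ref{lem:load}(i). Let $s_i$ and $t_i$ label geodesics of $G$ from $p_i$ to $q_i$ and from $p_{i+1}$ to $q_i$ respectively. Put
\[
a_i=s_ius_i^{-1},\qquad b_i=t_iut_i^{-1}.
\]
These words have length at most $3\tau+32R\le35\tau$. When read with the arrow at $p_i$ and $p_{i+1}$ respectively, they perform the same operations on the lamps of $D_i$, and none elsewhere. Lemma~\ref{lem:commute} with $\rho=17R$ shows that $a_iw_i=w_ib_i$ and $b_ia_{i+1}=a_{i+1}b_i$ in $X_{140R}$. Hence $w_ia_{i+1}b_i^{-1}=a_i^{-1}w_ia_{i+1}$ in this group, and
\[
\prod_{i=1}^k w_ia_{i+1}b_i^{-1}=a_1^{-1}(w_1\cdots w_k)a_1 .
\]
Let $\gamma'$ be the loop at $x_1a_1$ labelled by the left-hand side. It is $140R$-homotopic to $\gamma$ and satisfies the length bound.

The $i$-th factor labels a path from $x_ia_i$ to $x_{i+1}a_{i+1}$. While $w_ia_{i+1}$ is read, the colouring on $D_i$ is that of $x_ia_i$, so the distance to $x_i$ is at least $\tau$. While $b_i^{-1}$ is read, the colouring on $D_{i+1}$ is that of $x_{i+1}a_{i+1}$, so the distance to $x_{i+1}$ is at least $\tau$. Thus $d(\gamma,\gamma')\ge\tau-|\gamma|$.
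\end{proof}

\subsection{Loops that are hard to push}

Fix an integer $r\ge2$. For $y=(e,h)\in Y$, choose $h_1\in H$ at distance $r+1$ from $h$. Let $\lambda_y$ be the loop at $y$ that changes the colour at $h$ by a generator, does the same at $h_1$, restores the colour at $h$, restores the colour at $h_1$, and returns to $h$. The arrow moves along geodesics, so $|\lambda_y|=4r+8$.

\begin{proposition}\label{prop:hard}
Let $\nu$ be a path in $Y$ from $y=(e,h)$ to $y'=(e',h')$, and suppose that $d(h,h')\ge3r(J+1)$ for an integer $J\ge2$. Put $\delta=\lambda_y\nu\lambda_{y'}\nu^{-1}$. Then every loop $\delta'$ that is $r$-homotopic to $\delta$ satisfies
\[
|\delta'|\ge J\bigl(d(\delta,\delta')-2|\delta|\bigr).
\]
\end{proposition}

\begin{proof}
For $1\le j\le J$, let $Z_j=\{q\in H:|d(h,q)-3rj|\le r\}$. These sets and the balls $B(h,r)$, $B(h',r)$ are pairwise disjoint.

\begin{claim}\label{claim:cross}
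For each $j$, there are vertices $y_j\in\delta$ and $z_j\in\delta'$ whose arrows are at distance $3rj$ from $h$ and whose colourings agree outside $Z_j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:cross}]
We mark some unoriented edges of $Y$ with letters.
\begin{itemize}
\item An edge changing the colour at $h$ is marked $\mathsf a$ if its two colourings agree with $e$ outside $B(h,r)$, and exactly one of them has colour $e(h)$ at $h$.
\item The edges marked $\mathsf a'$ are defined in the same way from $(e',h')$.
\item An edge moving the arrow between the spheres of radii $3rj$ and $3rj+1$ around $h$ is marked $\mathsf b_\omega$, where $\omega$ is the restriction of its colouring to $H\setminus Z_j$.
\end{itemize}
We regard the letters as the generators of a free product $\Pi$ of groups of order two.

Consider a loop of length at most $r$. If it contains an edge marked $\mathsf a$, its arrow stays in $B(h,r)$, so its colouring equals $e$ outside this ball throughout. Its marked edges are then exactly those where the colour at $h$ becomes, or ceases to be, $e(h)$. They are all marked $\mathsf a$, and their number is even. The same holds for $\mathsf a'$. If the loop contains an edge marked $\mathsf b_\omega$, its arrow stays in $Z_j$. Its marked edges are then the crossings between the two spheres. They are all marked $\mathsf b_\omega$, and their number is even. In all cases the loop spells the trivial element of $\Pi$. It follows that $\delta$ and $\delta'$ spell conjugate elements of $\Pi$, and so their cyclic words have the same cyclic reduction.

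The loop $\lambda_y$ has exactly one edge marked $\mathsf a$, because the colour at $h_1\notin B(h,r)$ differs from $e(h_1)$ when the colour at $h$ is restored. It has no edge marked $\mathsf a'$. The symmetric statements hold for $\lambda_{y'}$, and $\nu$ is traversed twice. So $\mathsf a$ and $\mathsf a'$ each occur an odd number of times in the cyclic word of $\delta$. Moreover, each arc of this word between an $\mathsf a$ and an $\mathsf a'$ contains an odd number of letters of type $\mathsf b$, since the spheres separate $h$ from $h'$. Both properties survive the cancellation of two adjacent equal letters. Hence the cyclic reduction contains some letter $\mathsf b_\omega$. This letter marks an edge of $\delta$ and an edge of $\delta'$, and we take suitable endpoints of these edges.
\renewcommand{\qedsymbol}{$\blacksquare$}
\end{proof}

Let $i\ne j$. The colourings of $y_i$ and $z_i$ agree on $Z_j$, so $d_{Z_j}(y_i,z_i)\le6ri\le2|\nu|\le|\delta|$ by~\eqref{eq:dZ}. Using~\eqref{eq:dZ} again,
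\begin{align*}
d(\delta,\delta')\le d(y_j,z_j)=d_{Z_j}(y_j,z_j)&\le d(y_j,y_i)+d_{Z_j}(y_i,z_i)+d(z_i,z_j)\\
&\le2|\delta|+d(z_i,z_j).
\end{align*}
The loop $\delta'$ thus visits $J$ vertices at pairwise distances at least $d(\delta,\delta')-2|\delta|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:4}

Fix a $C$-pair $(\varphi,\psi)$ between $X$ and $Y$, and put $\theta=\pi\circ\varphi\colon X\to H$. Each statement below has a counterpart for $\psi$.

\subsection{Boxes are sent into boxes}

\begin{proposition}\label{prop:box}
There is an integer $K_1$ such that $\varphi(\Bx(x,R))\subset\Bx(\varphi(x),K_1R)$ for all $x\in X$ and all integers $R\ge1$.
\end{proposition}

\begin{proof}
In this proof, implied constants depend only on $C$. We first find an integer $T\ge2$, depending only on $C$, with the following property:
\begin{equation}\label{eq:key}
\begin{gathered}
\text{if $\mu$ is a path from $x$ to $x'$ in $\Bx(x,R)$ and $T|\mu|\le V_X(R)$,}\\
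\text{then $d(\theta(x),\theta(x'))=O(R)$.}
\end{gathered}
\end{equation}
As $\theta$ is $C$-Lipschitz, we may assume that $|\mu|\ge R$. Take $r=280C^2R$, and let $\lambda=\lambda_{\varphi(x)}$ and $\lambda'=\lambda_{\varphi(x')}$ be the corresponding loops in $Y$. With the notation of Lemma~\ref{lem:pull}, put
\[
\gamma=\lambda^*\,\mu\,(\lambda')^*\,\mu^{-1},\qquad\delta=\lambda\,\varphi(\mu)\,\lambda'\,\varphi(\mu)^{-1}.
\]
Both loops have length $O(|\mu|)$, and $\varphi(\gamma)$ is $r$-homotopic to $\delta$.

The loops $\lambda^*$ and $(\lambda')^*$ have length $O(R)$, so $\gamma$ is made of $O(1)$ paths, each contained in the box of radius $2R$ around its initial vertex. Apply Proposition~\ref{prop:push} with radius $2R$ and $\tau=T|\mu|$, and let $\delta'=\varphi(\gamma')$. Then $\delta'$ is $r$-homotopic to $\delta$. We have $d(x,\gamma')\ge\tau-|\gamma|$ and $\varphi(x)\in\delta$. So, by~\eqref{eq:lower}, there is an integer $C_0\ge1$, depending on $C$ but not on $T$, such that
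\[
|\delta'|\le C_0\tau\qquad\text{and}\qquad d(\delta,\delta')-2|\delta|\ge\tau/C-C_0|\mu| .
\]
Choose $T=2CC_0$, so that the last quantity equals $\tau/(2C)$. The conclusion of Proposition~\ref{prop:hard} then fails for $J=2CC_0+1$. Therefore $d(\theta(x),\theta(x'))<3r(J+1)$, which proves~\eqref{eq:key}.

Now let $x'\in\Bx(x,R)$. If $N$ is infinite, \eqref{eq:key} applies to any path from $x$ to $x'$ in the box. If $N$ is finite, Lemma~\ref{lem:load}(ii) gives such a path $\mu$ with $T|\mu|\le4TV_X(R)\le V_X(12TR)$, and we apply~\eqref{eq:key} with radius $12TR$. In both cases $d(\theta(x),\theta(x'))=O(R)$. So, along the image of any path in $\Bx(x,R)$ starting at $x$, the arrow stays within $O(R)$ of $\theta(x)$, and no colour further away is changed.
\end{proof}

By Lemma~\ref{lem:load}, a wreath product is exceptional if and only if its boxes of radius $R$ have diameter $O(R)$. Proposition~\ref{prop:box} and~\eqref{eq:lower} therefore show that $X$ is exceptional if and only if $Y$ is. \emph{Until Section~\ref{sec:end}, we assume that neither is exceptional.}

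\begin{lemma}\label{lem:sublinear}
For every $\varepsilon>0$ there is $L_\varepsilon$ such that, for all $x,x'\in X$,
\[
d(\theta(x),\theta(x'))\le C\,d(\pi(x),\pi(x'))+\varepsilon\,d(x,x')+L_\varepsilon .
\]
If $N$ is infinite and $\pi(x)=\pi(x')$, then $d(\theta(x),\theta(x'))\le2K_1$.
\end{lemma}

\begin{proof}
Let $x=(c,p)$ and $x'=(c',p)$ have the same arrow, and put $D=d(x,x')$. Suppose that $d(\theta(x),\theta(x'))>2K_1R$ for some integer $R\ge1$. For an integer $1\le\tau\le V_X(R)$, take $z=(c\xi,p)$ as in Lemma~\ref{lem:load}(i). Let $z'=(c'',p)$, where $c''=c\xi$ on $B(p,R)$ and $c''=c'$ elsewhere. Then $z\in\Bx(x,R)$, $z'\in\Bx(x',R)$, and $d(z,z')=d_{G\setminus B(p,R)}(x,x')\le D$.

The ball $Z=B(\theta(x),K_1R)$ is disjoint from $B(\theta(x'),K_1R)$. By Proposition~\ref{prop:box}, the colourings of $\varphi(x),\varphi(z)$ agree outside $Z$, and those of $\varphi(x'),\varphi(z')$ agree on $Z$. Hence
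\[
\tau/C-2\le d_Z(\varphi(x),\varphi(z))\le CD+d_Z(\varphi(x'),\varphi(z'))+CD\le2CD+K_1R .
\]
As $\tau$ was arbitrary, $V_X(R)\le C(2CD+K_1R+2)$.

If $N$ is infinite, this is absurd already for $R=1$, which proves the second assertion. In general, given $\eta>0$, it is absurd for $R=\lceil\eta D\rceil$ once $D$ is large, by Lemma~\ref{lem:load}(iii). This proves the first assertion when the arrows agree. To reduce to this case, move the arrow of $x'$ to $\pi(x)$. This moves $\theta(x')$ by at most $C\,d(\pi(x),\pi(x'))$, and at most doubles $d(x,x')$.
\end{proof}

\subsection{From a sublinear error to a bounded one}

For a colouring $c$, define $\beta_c\colon G\to H$ by $\beta_c(g)=\theta(c,g)$. We now show that these maps are uniformly close to each other. For infinite lamps this is contained in Lemma~\ref{lem:sublinear}, so the present subsection is only needed for finite lamps.

\begin{lemma}\label{lem:leaf}
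There is $K_2\ge1$ such that, for all colourings $c$ and all $g,g'\in G$:
\begin{enumerate}[label=(\roman*)]
\item $d(g,g')\le K_2\,d(\beta_c(g),\beta_c(g'))+K_2$;
\item every point of $H$ is within $K_2$ of $\beta_c(G)$;
\item if the colourings of $\varphi(c,g)$ and $\varphi(c,g')$ differ at $q$, then every path in $H$ from $\beta_c(g)$ to $\beta_c(g')$ meets $B(q,K_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{lem:sublinear} for $\psi$ to the points $\varphi(c,g)$ and $\varphi(c,g')$, with $\varepsilon=1/(2C)$. This gives
\[
d(g,g')-2C\le C\,d(\beta_c(g),\beta_c(g'))+\tfrac12d(g,g')+L_\varepsilon .
\]

(ii) Given $h\in H$, choose $g$ minimising $D=d(\beta_c(g),h)$. Let $y$ be obtained from $\varphi(c,g)$ by moving the arrow to $h$, and write $\psi(y)=(c',g')$. This vertex is within $C(D+1)$ of $(c,g)$, hence within $2C(D+1)$ of $(c,g')$. Also $d(\theta(c',g'),h)\le C$. Lemma~\ref{lem:sublinear} with $\varepsilon=1/(4C)$ gives $D\le d(\beta_c(g'),h)\le\frac12(D+1)+L_\varepsilon+C$, so $D$ is uniformly bounded.

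(iii) Let $\eta$ be such a path. By (i) and (ii), there is a path from $g$ to $g'$ in $G$ whose image under $\beta_c$ stays uniformly close to $\eta$. Follow it in $X$ with the constant colouring $c$, and apply $\varphi$. Along the resulting path, the arrow stays uniformly close to $\eta$, and it must visit $q$. It remains to enlarge $K_2$.
\end{proof}

The next lemma provides a modification of the colouring near $g$ that leaves a trace near $\beta_c(g)$, wherever the arrow is.

\begin{lemma}\label{lem:marker}
There is $K_3\ge1$ such that, for each $g\in G$, some colouring $\xi$ supported in $B(g,K_3)$ has the following properties for all $(c,p)\in X$. First, $d((c,g),(c\xi,g))\le K_3$. Second, the colourings of $\varphi(c,p)$ and $\varphi(c\xi,p)$ differ somewhere in $B(\beta_c(g),K_3)$.
\end{lemma}

\begin{proof}
Let $\xi$ be given by Lemma~\ref{lem:load}(i) at the position $g$, for integers $R$ and $\tau\le V_X(R)$ to be chosen. Implied constants will depend only on $C,K_1,K_2$. Put $Z=B(\beta_c(g),K_1R)$. By Proposition~\ref{prop:box}, we have $\beta_{c\xi}(g)\in Z$ and
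\[
d_Z(\varphi(c,g),\varphi(c\xi,g))=d(\varphi(c,g),\varphi(c\xi,g))\ge\tau/C-2 .
\]
Move the arrows of $(c,g)$ and $(c\xi,g)$ along a geodesic from $g$ to $p$. By Lemma~\ref{lem:leaf}(i), after $O(R)$ steps the arrows of both images remain at distance more than $C$ from $Z$. From then on, their colourings on $Z$ do not change.

Suppose that the colourings of $\varphi(c,p)$ and $\varphi(c\xi,p)$ agree on $Z$. Then the same holds with $p$ replaced by some $p'$ satisfying $d(g,p')=O(R)$. By~\eqref{eq:dZ}, we get $d_Z(\varphi(c,p'),\varphi(c\xi,p'))=O(R)$, and the triangle inequality gives $\tau=O(R)$. By Lemma~\ref{lem:load}(iii), we can fix $R$ and $\tau$, independently of $g,c,p$, for which this bound fails. Take $K_3=K_1R+3\tau$.
\end{proof}

\begin{proposition}\label{prop:bounded}
The distance $d(\beta_c(g),\beta_{c'}(g))$ is bounded independently of $c$, $c'$ and $g$.
\end{proposition}

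\begin{proof}
Fix an integer $K\ge K_2+CK_3$. Fix $g$, and let $\xi$ be given by Lemma~\ref{lem:marker}. For $x=(c,p)$, put $\hat x=(c\xi,p)$ and $h(x)=\beta_c(g)$. Let $\Sigma(x)\subset H$ be the set where the colourings of $\varphi(x)$ and $\varphi(\hat x)$ differ. Then:
\begin{enumerate}[label=(\alph*)]
\item $\Sigma(x)$ meets $B(h(x),K)$;
\item $\Sigma(x)\subset W^{+K}$ for every connected set $W\subset H$ containing $h(x)$, $\theta(x)$ and $\theta(\hat x)$.
\end{enumerate}
Property (a) is Lemma~\ref{lem:marker}. For (b), let $q\in\Sigma(x)$. Two consecutive terms of the sequence $\varphi(c,p)$, $\varphi(c,g)$, $\varphi(c\xi,g)$, $\varphi(c\xi,p)$ have different colours at $q$. The two middle terms are within $CK_3$ of each other, which settles their case. For the first two terms, apply Lemma~\ref{lem:leaf}(iii) to a path in $W$. For the last two, apply it to a path in the union of $W$ and a geodesic from $\beta_c(g)$ to $\beta_{c\xi}(g)$.

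Let $\rho\ge K_3$ be an integer. If $d(\pi(x),g)>\rho$, then Lemma~\ref{lem:leaf}(i) shows that $\theta(x)$ and $\theta(\hat x)$ are at distance at least $\rho/K_2-1-K$ from $h(x)$. If $d(\pi(x),g)=\rho+1$, then $d(x,\hat x)\le2\rho+2+K_3$, so $d(\theta(x),\theta(\hat x))=o(\rho)$ uniformly, by Lemma~\ref{lem:sublinear}. We can thus fix $\rho$, independently of $g$, so that:
\begin{enumerate}[label=(\alph*),start=3]
\item if $d(\pi(x),g)>\rho$, then $\theta(x)$ and $\theta(\hat x)$ lie outside $B(h(x),6K+C)$;
\item if $d(\pi(x),g)=\rho+1$, then they lie in the same component of $H\setminus B(h(x),2K)$.
\end{enumerate}

\begin{claim}\label{claim:component}
If $c$ and $c'$ agree outside one component $U$ of $G\setminus B(g,\rho)$, then $d(\beta_c(g),\beta_{c'}(g))\le4K$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:component}]
Choose $p\in U$ at distance $\rho+1$ from $g$, and a path $x_0,\dots,x_k$ from $(c,p)$ to $(c',p)$ whose arrow stays in $U$. As $U$ misses the support of $\xi$, the sequence $\hat x_0,\dots,\hat x_k$ is also a path. Put $h_t=h(x_t)$. By (d), one component $\Omega$ of $H\setminus B(h_0,2K)$ contains both $\theta(x_0)$ and $\theta(\hat x_0)$. Consider the statement
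\begin{center}
$(\mathrm P_t)$\quad the arrow stays in $\Omega$ along $\varphi(x_0,\dots,x_t)$ and along $\varphi(\hat x_0,\dots,\hat x_t)$.
\end{center}
It holds for $t=0$. If $(\mathrm P_t)$ holds and $d(h_0,h_t)\le4K$, then by (c) the balls of radius $C$ around $\theta(x_t)$ and $\theta(\hat x_t)$ lie in $\Omega$, so $(\mathrm P_{t+1})$ holds. It therefore suffices to show that $(\mathrm P_t)$ implies $d(h_0,h_t)\le4K$.

Assume $(\mathrm P_t)$ and $d(h_0,h_t)>4K$. No colour outside $\Omega$ changes along the two image paths, so
\[
\Sigma(x_t)\setminus\Omega=\Sigma(x_0)\setminus\Omega .
\]
By (a) there is $q_0\in\Sigma(x_0)\cap B(h_0,K)$. Since $d(q_0,\Omega)>K$, we have $q_0\in\Sigma(x_t)$. Let $\eta$ be a shortest path from $h_t$ to $\Omega$. Property (b) for $x_t$ and $W=\Omega\cup\eta$ shows that $\eta$ passes within $K$ of $q_0$, hence within $2K$ of $h_0$. Thus $d(h_t,\Omega)=|\eta|>2K$.

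By (a) again, there is $q_t\in\Sigma(x_t)\cap B(h_t,K)$. This point is at distance more than $K$ from the connected set $\Omega\cup B(h_0,2K)$. It lies outside $\Omega$, so it belongs to $\Sigma(x_0)$. This contradicts (b) for $x_0$.
\renewcommand{\qedsymbol}{$\blacksquare$}
\end{proof}

For arbitrary $c$ and $c'$, pass from one to the other by changing the colouring first on $B(g,\rho)$, and then on each component of its complement in turn. There are at most $|B(g,\rho+1)|$ components. Proposition~\ref{prop:box} and Claim~\ref{claim:component} give $d(\beta_c(g),\beta_{c'}(g))\le K_1\rho+4K|B_G(1,\rho+1)|$.
\end{proof}

\subsection{End of the proof}\label{sec:end}

In the non-exceptional case, Proposition~\ref{prop:bounded} says that $\theta$ has uniformly bounded oscillation on the fibres of $\pi$.

Suppose now that $X$ and $Y$ are exceptional. If $\Z$ has index $j$ in $G$, then $\pi^{-1}(\Z)\cong N^j\wr\Z$ has finite index in $X$. One of its Cayley graphs is the Diestel--Leader graph $\mathrm{DL}(a,a)$ with $a=|N|^j$, and $\pi$ is the height function. The same holds for $Y$. Eskin, Fisher and Whyte proved that every quasi-isometry $\mathrm{DL}(a,a)\to\mathrm{DL}(b,b)$ is at bounded distance from a height-respecting one; in other words, it sends level sets of the height into uniform neighbourhoods of level sets (see~\cite[Theorem~2.1 and the paragraph following it]{EFW13} and~\cite[Section~6]{EFW12}). So the same conclusion holds for $\theta$.

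In all cases, after bounded perturbations and after enlarging $C$, we may therefore write
\[
\varphi(c,p)=(\alpha_p(c),\beta(p)),\qquad\psi(e,q)=(\bar\alpha_q(e),\bar\beta(q)).
\]
Then $(\beta,\bar\beta)$ is a $C$-pair, which proves the first assertion of Theorem~\ref{thm:A}. Let $A\subset G$ be connected and let $p,p'\in A$. Applying $\varphi$ to a path whose arrow stays in $A$, we get
\begin{equation}\label{eq:local}
c=c'\text{ outside }A\quad\Longrightarrow\quad\alpha_p(c)=\alpha_{p'}(c')\text{ outside }\beta(A)^{+C}.
\end{equation}

Assume that $G$ is one-ended. There is an integer $\rho$ such that, for each $g$, any two points outside $B(g,\rho)$ are joined by a path avoiding $B(g,C^2+C)$. For $h\in H$ we have $\beta^{-1}(B(h,C))\subset B(\bar\beta(h),C^2+C)$. So, by~\eqref{eq:local}, the colour $\alpha_p(c)(h)$ is the same for all $p\notin B(\bar\beta(h),\rho)$. Call it $\alpha(c)(h)$.

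For any $(c,p)$, the maps $\alpha(c)$ and $\alpha_p(c)$ can differ only at points $h$ with $d(\bar\beta(h),p)\le\rho$. These points lie within $C\rho+C$ of $\beta(p)$; in particular $\alpha(c)$ is finitely supported. At such a point, the two colours are within $C(2\rho+1)$ of each other in $M$, as one sees by moving $p$ to distance $2\rho+1$. Hence $\varphi$ is at bounded distance from $(c,p)\mapsto(\alpha(c),\beta(p))$. Since $H$ is quasi-isometric to $G$, it is one-ended, and the same argument applies to $\psi$. This proves Theorem~\ref{thm:A}.\qed

\begin{remark}\label{rem:ends}
If $G$ has more than one end, $N\wr G$ has self-quasi-isometries that are not at bounded distance from aptolic ones, as observed in~\cite{GT24b} for finite lamps. Take an infinite $U\subset G$ with infinite complement and finite boundary, and take $a\in N\setminus\{1\}$. Put $\xi_p(g)=a^{\mathbf 1_U(g^{-1}p)-\mathbf 1_U(g^{-1})}$. For adjacent $p,p'$, the maps $\xi_p$ and $\xi_{p'}$ differ only at bounded distance from $p$. So each $\xi_p$ is finitely supported, and $(c,p)\mapsto(c\xi_p,p)$ is biLipschitz. If this map were close to an aptolic one, the supports of the $\xi_p$ would have bounded size. The cocycle $p\mapsto\mathbf 1_{Up^{-1}}-\mathbf 1_U\in\ell^2(G)$ would then be bounded, hence a coboundary. Thus $\mathbf 1_U$ would differ from a constant by an $\ell^2$ function, which is false.
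\end{remark}

\section{Applications}\label{sec:5}

Quasi-isometries are normalised as in Section~\ref{sec:end}.

\subsection{Lamps of polynomial growth}

The next two lemmas are versions of observations from~\cite{BGT24} and~\cite{GT24b} respectively.

\begin{lemma}\label{lem:embed}
For all non-empty finite connected sets $A\subset G$ and $B\subset H$, there are quasi-isometric embeddings $N^{|A|}\to M^{|\beta(A)^{+C}|}$ and $M^{|B|}\to N^{|\bar\beta(B)^{+C}|}$.
\end{lemma}

\begin{proof}
Fix $p\in A$. By~\eqref{eq:local}, $\varphi$ maps $\mathcal L(A)\times\{p\}$ into $\alpha_p(1)\mathcal L(\beta(A)^{+C})\times\{\beta(p)\}$. With their induced metrics, these sets are biLipschitz equivalent to the stated powers of $N$ and $M$. The second embedding comes from $\psi$.
\end{proof}

\begin{lemma}\label{lem:lift}
If $\varphi=(\alpha,\beta)$ is aptolic, then $\alpha$ is a bijection. If moreover $\beta$ is quasi-$k$-to-one, so is $\varphi$.
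\end{lemma}

\begin{proof}
Let $(\bar\alpha,\bar\beta)$ be a quasi-inverse. The colourings $\bar\alpha(\alpha(c))$ and $c$ agree outside $B(p,C)$ for every $p$, so they are equal. By symmetry, $\alpha$ is a bijection. For a finite $S\subset Y$, put $S_e=\{q:(e,q)\in S\}$. Then $|\varphi^{-1}(S)|=\sum_e|\beta^{-1}(S_e)|$ and $\sum_e|\partial S_e|\le|\partial S|$, which gives the second assertion.
\end{proof}

We also use Dyubina's observation~\cite{Dyu00}: a biLipschitz equivalence $N\to N'$, translated so as to fix $1$ and applied to each lamp, gives an aptolic biLipschitz equivalence $N\wr G\to N'\wr G$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:embed}, each of $N,M$ embeds quasi-isometrically in a power of the other. So $M$ is infinite and has polynomial growth, of some degree $m\ge1$. Comparing growth degrees in the same lemma gives
\[
n|A|\le m\,|\beta(A)^{+C}|\qquad\text{and}\qquad m|B|\le n\,|\bar\beta(B)^{+C}|
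\]
for finite connected $A$ and $B$.\footnote{These inequalities replace~\cite[Claim~4.1]{Dum25}, which we do not use. In the version of February 2025, that claim is the equality $n|A|=m|\beta(A)^{+K}|$, which fails for the identity map when $K\ge1$.} Lemma~\ref{lem:criterion} now gives (i).

If $G$ is one-ended, (ii) follows from (i), Theorem~\ref{thm:A} and Lemma~\ref{lem:lift}. If $G$ has infinitely many ends, it is non-amenable. So is $N\wr G$, and (ii) is automatic.

For (iii), note that the scaling group is unchanged by biLipschitz equivalences and by passing to finite-index subgroups. Replacing $N$ by a power, we may thus assume that $G=\Z$. Let $\ell$ be a prime. By Gromov's theorem~\cite{Gro81}, a finite-index subgroup of $N$ surjects onto $\Z$. Hence $N$ has a subgroup $N'$ of index $j\ell$ for some $j\ge1$. Choosing coset representatives, we see that $N$ is biLipschitz equivalent to $P\times\Z_\ell$, where $P=N'\times\Z_j$. So $N\wr\Z$ is biLipschitz equivalent to
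\[
\Lambda=(P\times\Z_\ell)\wr\Z=\bigl(P^{(\Z)}\times\Z_\ell[t^{\pm1}]\bigr)\rtimes\Z .
\]
Multiplying the coordinate in $\Z_\ell[t^{\pm1}]$ by $1-t$ defines an injective endomorphism of $\Lambda$, whose image has index $\ell$. Thus $1/\ell\in\Sc(N\wr\Z)$ for every prime $\ell$, and so $\Q_{>0}\subset\Sc(N\wr G)$. Finally, if $\varphi$ is quasi-$\frac mn$-to-one, its composition with a quasi-$2$-to-one self-quasi-isometry of the amenable group $N\wr G$ is not.
\end{proof}

\subsection{Virtually abelian lamps}

The following construction is essentially that of~\cite[Theorems~3.11 and~3.12]{GT24b} and~\cite[Proposition~5.1]{Dum25}.

\begin{lemma}\label{lem:flex}
Suppose that $N$ and $M$ are biLipschitz equivalent to finite products of groups $\prod_iP_i^{a_i}$ and $\prod_iP_i^{b_i}$, with $a_i,b_i\ge1$. If $\beta\colon G\to H$ is quasi-$\frac{b_i}{a_i}$-to-one for every $i$, then it is induced by an aptolic quasi-isometry $N\wr G\to M\wr H$.
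\end{lemma}

\begin{proof}
By Dyubina's observation, we may assume that $N$ and $M$ are equal to these products. The composition
\[
G\times\Z_{a_i}\longrightarrow G\xrightarrow{\ \beta\ }H\longrightarrow H\times\Z_{b_i}
\]
is quasi-one-to-one, so it is at bounded distance from a bijection $\sigma_i$. An element of $N^{(G)}$ is a tuple of finitely supported maps $G\times\Z_{a_i}\to P_i$. Transporting these maps by the $\sigma_i$ defines a bijection $\alpha\colon N^{(G)}\to M^{(H)}$. The maps $(\alpha,\beta)$ and $(\alpha^{-1},\bar\beta)$ send adjacent vertices to vertices at bounded distance, and they are quasi-inverse to each other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Item (i) follows from Theorem~\ref{thm:B}(i) and from Lemma~\ref{lem:flex}, applied with the single factor $\Z$.

Let $G$ be amenable and one-ended. A biLipschitz equivalence $A_1\wr G\to A_2\wr H$ is quasi-one-to-one, and it is quasi-$\frac{d_2}{d_1}$-to-one by Theorem~\ref{thm:B}(ii). So $d_1=d_2$, the induced map $G\to H$ is quasi-one-to-one, and Whyte's theorem applies. The converse follows from Lemmas~\ref{lem:flex} and~\ref{lem:lift} and Whyte's theorem.

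In the remaining cases, suppose that the two wreath products are quasi-isometric. If $G$ is non-amenable, Whyte's theorem applies directly. If $G$ is two-ended, item (i) and the same two lemmas give a quasi-isometry between them with a rational scaling factor. By Theorem~\ref{thm:B}(iii), we can correct this factor to $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $W_i$ and $W_i'$ be the groups obtained by deleting the first $i$ lamp groups, so that $W_r=\Z^k$ and $W'_r=\Z^{k'}$. They are all amenable. By Theorem~\ref{thm:B}(i), a quasi-isometry $W_0\to W_0'$ successively induces quasi-$\frac{m_i}{n_i}$-to-one quasi-isometries $\beta_i\colon W_i\to W_i'$ for $1\le i\le r$. In particular $k=k'$. For $1\le i<r$, Theorem~\ref{thm:B}(ii) shows that $\beta_i$ is also quasi-$\frac{m_{i+1}}{n_{i+1}}$-to-one, unless $W_{i+1}$ is two-ended. This exception occurs only when $i=r-1$ and $k=1$. The conditions are therefore necessary.

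Conversely, start with a quasi-$\frac{m_r}{n_r}$-to-one quasi-isometry of $\Z^k$, and lift it repeatedly using Lemmas~\ref{lem:flex} and~\ref{lem:lift}. If $k=1$ and $r\ge2$, use Theorem~\ref{thm:B}(iii) after the first lift to change the factor to $m_{r-1}/n_{r-1}$.
\end{proof}

\subsection{Finite lamps}

Over a base with infinitely many ends, quasi-isometries need not be aptolic, so the divisibility argument of~\cite{GT24b} is not available. The next proposition replaces it. We write $v_\ell$ for the $\ell$-adic valuation.

\begin{proposition}\label{prop:primes}
Let $E,F$ be non-trivial finite groups, and let $G$ have infinitely many ends. If $E\wr G$ and $F\wr H$ are quasi-isometric, then $|E|$ and $|F|$ have the same prime divisors.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:A} and Whyte's theorem, we may assume that $\beta$ is a bijection with inverse $\bar\beta$. We use it to identify the set $H$ with $G$, and all metric notions below refer to $G$. Define
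\[
\mathcal R=\{(c,\alpha_1(c)):c\in E^{(G)}\}\cup\{(\bar\alpha_1(e),e):e\in F^{(G)}\}.
\]
For $(c,e)\in\mathcal R$, we have $e=\alpha_1(c)$ and $c=\bar\alpha_1(e)$ outside a fixed ball around $1$. So, by~\eqref{eq:local}, there is $K$ with the following property. If $(c,e),(c',e')\in\mathcal R$ and $A\ni1$ is connected, then
\begin{equation}\label{eq:relation}
c=c'\text{ outside }A\quad\Longrightarrow\quad e=e'\text{ outside }A^{+K},
\end{equation}
and the same holds with the roles of $c,c'$ and $e,e'$ exchanged.

Call a non-empty set $U\subset G$ a \emph{cut} if $\partial U$ is finite; we allow $U=G$. For each cut, choose a finite connected set $T\supset\partial U$, containing $1$ if $1\in U$. Put $S_U=U\cap T^{+K}$. The set $A=T\cup(G\setminus U)$ is connected, contains $1$, and satisfies $A^{+K}\cap U=S_U$.

Consider the bipartite graph on $E^{(U)}\sqcup F^{(U)}$ with an edge between $c|_U$ and $e|_U$ for each $(c,e)\in\mathcal R$. It has no isolated vertex. By~\eqref{eq:relation}, two vertices with a common neighbour agree outside $S_U$. Hence, for each component $P\sqcup Q$, the set $P$ lies in one coset of the finite group $E^{S_U}$, and $Q$ lies in one coset of $F^{S_U}$.

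A \emph{block} over $U$ is a non-empty finite union of components. Equivalently, it is a pair $(P,Q)$ of non-empty finite sets such that
\[
c|_U\in P\iff e|_U\in Q\qquad\text{for all }(c,e)\in\mathcal R .
\]
Its \emph{ratio} is $|P|/|Q|$. The ratios of components take finitely many values, and the ratio of any block lies between the smallest and the largest of them. Let $\omega(U)\in[1,\infty)$ be the largest ratio divided by the smallest. If $G$ is partitioned into cuts $U_1,\dots,U_k$, then a product of blocks over the $U_i$ is a block over $G$. Therefore
\begin{equation}\label{eq:super}
\omega(U_1)\cdots\omega(U_k)\le\omega(G).
\end{equation}

\begin{claim}\label{claim:constant}
There is an infinite cut $U$ with $\omega(U)=1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:constant}]
By Stallings' theorem~\cite{Sta71}, $G$ acts cocompactly, with finite edge stabilisers, on an unbounded tree without leaves. This tree is not a line, as $G$ is not two-ended. Choose a hyperbolic element $g$ and a half-tree disjoint from its axis. The preimage $U_0$ of this half-tree under an orbit map is an infinite cut, and the translates $g^iU_0$ are pairwise disjoint. Discard the translate containing $1$, if there is one.

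For the other translates, we can take for $T$ the translates of a single set. The sets $S_{g^iU_0}$ then have bounded size, so $\omega(g^iU_0)$ takes finitely many values. The complement of finitely many of these translates is a cut. So, by~\eqref{eq:super}, only finitely many of them satisfy $\omega(g^iU_0)>1$.
\renewcommand{\qedsymbol}{$\blacksquare$}
\end{proof}

Let $\kappa$ be the common ratio of all blocks over this $U$. Suppose that a prime $\ell$ divides $|F|$ but not $|E|$. Let $D\subset U$ be finite, and consider the cut $U'=U\setminus D$. The group $E^{S_{U'}}$ has order prime to $\ell$, and it is a disjoint union of sets $P$ coming from components over $U'$. So some block $(P,Q)$ over $U'$ satisfies $\ell\nmid|P|$. Then $(E^D\times P,F^D\times Q)$ is a block over $U$, whence $v_\ell(\kappa)\le-|D|$. As $D$ can be arbitrarily large, this is a contradiction. The roles of $E$ and $F$ are symmetric.
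\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
A finite group $E$ is biLipschitz equivalent to $\prod_\ell(\Z_\ell)^{v_\ell(|E|)}$, so the conditions are sufficient by Lemma~\ref{lem:flex}. Conversely, let $\varphi\colon E\wr G\to F\wr H$ be a quasi-isometry. By Theorem~\ref{thm:A}, $G$ and $H$ are quasi-isometric. If they have infinitely many ends, they are non-amenable and Proposition~\ref{prop:primes} concludes.

If they are two-ended, the two groups contain $E^j\wr\Z$ and $F^{j'}\wr\Z$ with finite index, for some $j,j'\ge1$. By~\cite[Theorem~1.2]{EFW13}, $|E|^j$ and $|F|^{j'}$ are powers of a common integer, hence so are $|E|$ and $|F|$. Moreover, every scaling factor is realised between two-ended groups.

If they are one-ended, we may assume that $\varphi=(\alpha,\beta)$ is aptolic, and we argue as in~\cite{GT24b}. Let $A\subset G$ be finite and connected. By~\eqref{eq:local}, the set $\alpha^{-1}(\mathcal L(\beta(A)^{+C}))$ is a union of cosets of $\mathcal L(A)$. Since $\alpha$ is a bijection, $|E|^{|A|}$ divides $|F|^{|\beta(A)^{+C}|}$. Likewise, $|F|^{|B|}$ divides $|E|^{|\bar\beta(B)^{+C}|}$ for finite connected $B\subset H$. So $|E|$ and $|F|$ have the same prime divisors. For each such prime $\ell$, Lemma~\ref{lem:criterion} shows that $\beta$ is quasi-$\frac{v_\ell(|F|)}{v_\ell(|E|)}$-to-one. If $G$ is amenable, these quotients all equal one reduced fraction $s/r$, and then $|E|=a^r$ and $|F|=a^s$ for some integer $a$.
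\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
The criterion is Theorem~\ref{thm:E} with equal bases. For the second assertion, $N\wr G$ is amenable, and we check that $\Sc(N\wr G)=\{1\}$. For infinite $N$, this is Theorem~\ref{thm:B}(ii). For finite $N$, it follows from the last paragraph of the previous proof and Lemma~\ref{lem:lift}.
\end{proof}

\section{Comments and questions}\label{sec:6}

In Theorem~\ref{thm:B}(i) and (ii), polynomial growth only serves to compare powers of the lamp groups. The same proof gives the following.

\begin{proposition}\label{prop:general}
Suppose that there is no $a\ge1$ for which $N^{a+1}$ embeds quasi-isometrically in $N^a$. Then items (i) and (ii) of Theorem~\ref{thm:B} hold for every quasi-isometry $N\wr G\to M\wr H$, with $\frac mn$ replaced by
\[
\kappa=\sup\{a/b : N^a\text{ embeds quasi-isometrically in }M^b\}.
\]
The hypothesis holds if $N$ is infinite and has finite asymptotic dimension.
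\end{proposition}

\begin{proof}
If $N^a$ embeds in $M^b$ and $M^{b'}$ embeds in $N^{a'}$, then $N^{ab'}$ embeds in $N^{a'b}$, so $a/b\le a'/b'$. Together with Lemma~\ref{lem:embed}, this shows that $0<\kappa<\infty$ and that Lemma~\ref{lem:criterion} applies with $k=\kappa$. We conclude as for Theorem~\ref{thm:B}. Finally, if $N$ is infinite and $N^{a+1}$ embeds in $N^a$, then all powers of $N$ embed in $N^a$, and hence so do all $\Z^j$. Thus $N$ has infinite asymptotic dimension.
\end{proof}

Some hypothesis on the lamps is needed. The first Grigorchuk group has a finite-index subgroup $P$ containing a copy of $P\times P$ of finite index $j$~\cite[Chapter~VIII]{dlH00}. The group $\Gamma=P\times\Z_j$ has intermediate growth. It is biLipschitz equivalent to $P^2\times\Z_j^2=\Gamma^2$, hence to every power of $\Gamma$. Lemmas~\ref{lem:flex} and~\ref{lem:lift} then give $\Sc(\Gamma\wr\mathrm{BS}(1,2))\supset\Q_{>0}$. This answers~\cite[Question~6.2]{Dum25} negatively.

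Theorem~\ref{thm:A} does not by itself classify wreath products with arbitrary lamps. For general nilpotent lamps, a gap remains between our necessary conditions and the sufficient condition of Lemma~\ref{lem:flex}.

\begin{question}
Let $N,M$ be infinite nilpotent groups, and let $G,H$ be infinite and amenable. If $N\wr G$ and $M\wr H$ are quasi-isometric, is some power of $N$ quasi-isometric to some power of $M$?
\end{question}

Over two-ended bases, we have only bounded the scaling group from below.

\begin{question}
Does $\Sc(\Z\wr\Z)$ contain an irrational number?
\end{question}

\end{document}
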